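\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tf}{\tilde f}

\title{Physical measures of surface endomorphisms without unstable circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every $C^2$ partially hyperbolic endomorphism of $\bbT^2$ whose linearisation has no integer eigenvalue has a unique physical measure, and that its basin has full area. This fails in all other homotopy classes, where we show that closed unstable curves are the only obstruction to finitely many physical measures describing almost every orbit. We assume no genericity, no transversality and nothing about the centre exponent.

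\medskip
\noindent\textbf{Keywords:} Partial hyperbolicity, Non-invertible dynamics, Physical measures.
\end{abstract}
\maketitle

\section{Introduction}

One purpose of classifying partially hyperbolic systems is to learn how their orbits behave. On surfaces the topological picture is known. A partially hyperbolic endomorphism is leaf conjugate to a linear map unless it has a periodic centre annulus \cite{HH22}, and such annuli occur in every expanding homotopy class with integer eigenvalues \cite{HH20}. The statistics of orbits, however, have been described only for generic maps or under hypotheses on Lyapunov exponents. In this paper we describe them for every map that avoids a single geometric obstruction.

We first recall the definitions. A local diffeomorphism $f:\bbT^2\to\bbT^2$ is a \emph{partially hyperbolic endomorphism} if there is a continuous family of closed cones which $Df$ maps strictly into itself, and whose vectors are expanded by some $Df^k$. Such a map has an invariant centre direction $E^c$. Its \emph{linearisation} is the integer matrix $A$ that it induces on $\pi_1(\bbT^2)$. The \emph{basin} of an invariant probability measure $\mu$ is the set of points $p$ such that $\frac1n\sum_{j<n}\delta_{f^jp}\to\mu$, and $\mu$ is \emph{physical} if its basin has positive area.

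Our first result shows that the homotopy class alone can force the simplest statistical behaviour.

\begin{theorem}\label{thm:A}
Let $f$ be a $C^2$ partially hyperbolic endomorphism of $\bbT^2$ whose linearisation has no integer eigenvalue. Then $f$ has a unique physical measure, and the basin of this measure has full area. Moreover, the measure depends continuously on $f$ in the $C^2$ topology.
\end{theorem}

The main difficulty is a vanishing centre exponent. We deal with it by a coupling which always breaks down, but only after an infinite expected time. Suppose two unstable curves cross, and that the centre is nearly isometric. A point of one curve at distance $\delta$ from the crossing follows the other curve for a time of order $1/\delta$, and $\int_0 d\delta/\delta$ diverges. The same divergence makes a neutral fixed point of a $C^2$ interval map trap orbits for an infinite expected time. In Section~\ref{sec:neutral} we show that it persists however the centre derivative fluctuates, and that it forces uniqueness of the $u$-Gibbs measure.

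The argument applies in all homotopy classes. Each choice of past orbit for a point determines an unstable curve through it. We call such a curve an \emph{unstable circle} if it is closed.

\begin{theorem}\label{thm:B}
Let $f$ be a $C^2$ partially hyperbolic endomorphism of $\bbT^2$ with no unstable circle. Then $f$ has finitely many physical measures. They are ergodic, their supports are pairwise disjoint, and the union of their basins has full area.
\end{theorem}

Some hypothesis is needed, since $(x,y)\mapsto(2x,y)$ has no physical measure. Theorem~\ref{thm:B} does not require dynamical coherence, and it allows periodic centre annuli.

To place these results, we review what was known. Physical measures exist when the centre is mostly contracting \cite{BV00,Dol00} or mostly expanding \cite{ABV00}. When the centre is one-dimensional, almost every point with a non-zero centre exponent lies in the basin of a physical measure, but orbits with zero exponent may have no statistics at all \cite{CYZ20}. The closest result to ours is due to Tsujii \cite{Tsu05}, who proved that a generic $C^2$ partially hyperbolic endomorphism has finitely many physical measures whose basins have full area. He treats neutral measures by proving that they are absolutely continuous under a quantitative transversality condition, which is obtained by perturbation. Bortolotti \cite{Bor} carried this method to certain attractors in dimension three, and Tsujii and Zhang \cite{TZ26} study perturbations of time-one maps of generic volume-preserving Anosov flows. Here the transversality condition is replaced by one topological crossing, which may be arbitrarily degenerate.

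Cantarino and Santiago \cite{CS24} proved a rigidity theorem for fully supported $u$-Gibbs measures of surface endomorphisms with positive centre exponent. They ask whether one such measure forces all $u$-Gibbs measures to have positive exponent. The proof of Theorem~\ref{thm:A} answers this positively when the linearisation has no integer eigenvalue.

Several of our tools have earlier sources. Section~\ref{sec:cross} is a surface version of the work of Avila, Crovisier and Wilkinson on $s$-transverse laminations \cite{ACW25}, and the finiteness of minimal laminations follows the scheme of \cite{CPS}. Coupling of unstable curves is used in \cite{Dol00} for negative exponents. Lemma~\ref{lem:cover} is modelled on random coverings of the line \cite{She72}, Lemma~\ref{lem:concat} on the Katznelson--Weiss proof of the ergodic theorem \cite{KW82}, and the counting in Lemma~\ref{lem:sign} on an entropy inequality of Einsiedler and Lindenstrauss \cite{EL03}.

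The incoherent examples of \cite{HH20} show that the hypothesis of Theorem~\ref{thm:A} is sharp.

\begin{corollary}\label{cor:C}
Let $A$ be a non-singular integer $2\times2$ matrix with an eigenvalue of modulus greater than $1$. Every $C^2$ partially hyperbolic endomorphism homotopic to $A$ has exactly one physical measure if and only if $A$ has no integer eigenvalue.
\end{corollary}

Two questions remain open. Unlike Tsujii, we do not prove that neutral physical measures are absolutely continuous. We also do not know whether it suffices to exclude periodic unstable circles in Theorem~\ref{thm:B}.

\section{Unstable leaves}\label{sec:prelim}

In this section we fix notation and prove a shadowing lemma for pairs of unstable curves. Throughout, $f$ is a $C^2$ partially hyperbolic endomorphism and $\tf$ is a lift to $\bbR^2$. We write $C$ for a large constant whose value may change, and $a\asymp b$ for $C^{-1}b\le a\le Cb$.

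Let $M$ be the inverse limit of $f$, with shift $F$ and projection $\pi:M\to\bbT^2$. We identify the invariant measures of $f$ with those of $F$. Each $x\in M$ has an unstable direction $E^u(x)$ and an unstable \emph{leaf}. The leaf is a line in $M$ which projects to a curve tangent to the cones. These curves have uniformly bounded curvature and vary continuously in the $C^1$ topology on compact pieces. An \emph{arc} is a compact interval $I$ in a leaf, and $|I|$ is its length. A \emph{lift} of a leaf or arc is a lift to $\bbR^2$ of its projection.

Fix a smooth foliation of $\bbT^2$ transverse to the cones, and call its leaves \emph{verticals}. After a small perturbation, one of the verticals is closed. By the Poincar\'e--Bendixson argument, a lifted leaf meets each lifted vertical at most once. So it is a properly embedded line, and its length inside a ball of radius $R\ge1$ is at most $CR^2$. Sliding along short verticals between curves tangent to the cones is uniformly bi-Lipschitz.

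Let $J^u(x)=\|Df|_{E^u(x)}\|$. Let $J^c(x)$ be the norm of the map induced by $Df$ on the quotient by $E^u$, where the quotient is identified with the vertical direction. Write $J^u_n$ and $J^c_n$ for the products along $n$ steps of an orbit. Then
\[
J^c_n(x)\asymp\|Df^n|_{E^c(\pi x)}\|\asymp\|(Df^n(\pi x))^{-1}\|^{-1}.
\]
The \emph{centre exponent} of an invariant measure is $\lambda^c(\mu)=\int\log J^c\,d\mu$.

The conclusion of Theorem~\ref{thm:B} passes from an iterate of $f$ to $f$, by averaging the measures. Until Section~\ref{sec:proofs} we therefore replace $f$ by an iterate, so that
\[
J^u\ge10,\qquad J^c\le J^u/2,
\]
and $Df$ at least halves angles inside the cones. We use bounded distortion freely: if $F^nI$ has bounded length, then $J^u_n$ and $J^c_n$ are constant on $I$ up to a bounded factor.

A \emph{lamination} is a non-empty compact union of leaves $K$ with $FK=K$. It is \emph{minimal} if it contains no smaller lamination. Every non-empty compact union of leaves which is forward or backward invariant contains a minimal lamination. Points of $M$ with the same projection are forward asymptotic, so distinct minimal laminations have disjoint projections.

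An invariant measure is \emph{$u$-Gibbs} if its conditional measures on leaves are absolutely continuous. We may realise $M$ as a partially hyperbolic attractor of the embedding $(p,v)\mapsto(f(p),\iota(p)+\eps v)$, where $\iota$ embeds $\bbT^2$ in $\bbR^4$. The following standard facts therefore apply; see \cite[Section 11.2]{BDV05} and \cite{CYZ20}.
\begin{enumerate}[label=(G\arabic*)]
\item The $u$-Gibbs measures on a lamination form a non-empty compact convex set. Their ergodic components are $u$-Gibbs and their supports are laminations.
\item On the arcs of a measurable partition, the conditional densities of a $u$-Gibbs measure are proportional to $\prod_{j\ge1}J^u(F^{-j}x_0)/J^u(F^{-j}x)$, with $x_0$ any point of the arc. In particular, on arcs of bounded length the conditional measures are comparable to normalised length.
\item If $I_n$ are unit arcs, every limit of $\frac1n\sum_{j<n}F^j_*\mathrm{Leb}_{I_n}$ is $u$-Gibbs. For almost every $p\in\bbT^2$, every limit of $\frac1n\sum_{j<n}\delta_{f^jp}$ is $u$-Gibbs.
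\item If $f_n\to f$ in $C^2$, every limit of $u$-Gibbs measures of the maps $f_n$ is a $u$-Gibbs measure of $f$.
\end{enumerate}

For positive exponents we use \cite[Theorem C and Lemma 5.6]{ABV00}. Given $c>0$, let $H_c$ be the set of $p$ with $\liminf\frac1n\log\|Df^n|_{E^c(p)}\|\ge c$. An iterate of $f$ is non-uniformly expanding on $H_c$, so those results give the first two statements below.

\begin{lem}\label{lem:abv}
Almost every point of $H_c$ lies in the basin of an ergodic absolutely continuous measure. Every forward invariant subset of $H_c$ with positive area has full area in some disc. Consequently, if $\nu$ is ergodic and absolutely continuous with $\lambda^c(\nu)>0$, then its support contains an open disc which meets the support of no other ergodic absolutely continuous measure.
\end{lem}

The last statement follows by applying the second to the intersection of the basin of $\nu$ with its support.

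The next lemma is where the $C^2$ hypothesis matters.

\begin{lem}\label{lem:shadow}
There is $\kappa>0$ with the following property. Let $x,y\in M$ be such that $\pi y$ is at signed distance $\delta$ from $\pi x$ along a vertical, and suppose that
\begin{equation}\label{eq:budget}
|\delta|\sum_{j=0}^nJ^c_j(x)\le\kappa.
\end{equation}
Then there are points $y_0=y,y_1,\dots,y_n$ such that $\pi y_j$ is at signed distance $\delta_j$ from $\pi F^jx$ along a vertical, and $y_{j+1}$ lies on the leaf of $Fy_j$ within $C|\delta_j|$ of it. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $|\delta_j|\asymp|\delta|J^c_j(x)$.
\item The point $z=F^{-n}y_n$ satisfies $J^u_n(z)\asymp J^u_n(x)$ and
\[
\sum_{j\le n}d(\pi F^jz,\pi F^jx)\le C|\delta|\sum_{j\le n}J^c_j(x).
\]
\item If $y'$ is a second such point with $\delta'\ne0$, and $\omega$ is the angle between $E^u(y)$ and $E^u(y')$, then
\[
\frac{\delta_n}{\delta_n'}=\frac{\delta}{\delta'}\exp O\Big(\omega+(|\delta|+|\delta'|)\sum_{j\le n}J^c_j(x)\Big).
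\]
\end{enumerate}
\end{lem}

\begin{proof}
Obtain $y_{j+1}$ by moving $Fy_j$ along its leaf to the vertical through $\pi F^{j+1}x$. Since $f$ is $C^2$ and leaves have bounded curvature,
\[
\delta_{j+1}=a\big(\pi F^jx,E^u(y_j)\big)\,\delta_j\,\big(1+O(|\delta_j|)\big).
\]
Here $a(p,E)$ is the factor by which $Df$ acts on vertical vectors modulo the direction $E$. It is bounded away from zero and Lipschitz in $E$, and $|a(\pi x,E^u(x))|=J^c(x)$. The angles $\omega_j$ between $E^u(y_j)$ and $E^u(F^jx)$ satisfy $\omega_{j+1}\le\omega_j/2+C|\delta_j|$. So, as long as $\sum|\delta_j|$ is small, $\sum\omega_j\le C$ and (i) holds. By (i) and \eqref{eq:budget}, $\sum|\delta_j|\le C\kappa$, and for small $\kappa$ the induction continues.

The point $F^jz$ is within $C\sum_{i\ge j}10^{j-i}|\delta_i|$ of $y_j$ along the leaf. Together with $\sum\omega_j\le C$, this gives (ii). For (iii), the angles between $E^u(y_j)$ and $E^u(y_j')$ satisfy the same recursion with error $C(|\delta_j|+|\delta_j'|)$, and we divide the two products.
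\end{proof}

We also need a partition of the leaves with a Markov property.

\begin{lem}\label{lem:plaques}
For each $L\ge10$ there is a Borel set $Z\subset M$ with $FZ\subset Z$ which cuts every leaf into arcs with lengths between $L$ and $5L$.
\end{lem}

\begin{proof}
Take finitely many compact transversals to the leaves which together meet every unit arc, each meeting any arc of length $2L$ at most once. Going through them in turn, keep each point whose distance along its leaf from the points already kept is at least $2L$. This gives a Borel set $Z_0$ with gaps between $2L$ and $4L+1$. For $x\in Z_0$, let $g(x)$ be a Borel choice of a nearest point of $Z_0$ to $Fx$ on its leaf. The limit $\sigma(x)=\lim F^{-n}g^n(x)$ is within $(2L+1)/9$ of $x$, and $F\sigma=\sigma g$. Take $Z=\sigma(Z_0)$.
\end{proof}

We call these arcs \emph{plaques}. The image of a plaque is a union of plaques.

\section{Crossing laminations}\label{sec:cross}

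Two leaves \emph{cross} if they have lifts $\gamma$ and $\gamma'$ such that $\gamma'$ meets both components of $\bbR^2\setminus\gamma$. Equivalently, an arc of $\gamma'$ is a graph along verticals over an arc of $\gamma$, with displacements of opposite signs at its ends. We then say that these arcs cross. Crossing persists under small perturbations, and no transversality is required. A lamination is \emph{crossing} if two of its leaves cross.

In this section, $K$ is a crossing minimal lamination. We first show that one crossing produces every finite configuration of nearly parallel leaves.

Let $S\subset[0,1]$ be a finite set containing $0$ and $1$. We say that $S$ \emph{appears at} $x\in K$ if the following holds for all $R,\eps>0$. There are arcs $\gamma_a\subset K$, for $a\in S$, which are $\eps$-close in $M$ to the arc of radius $R$ about $x$, and whose vertical displacements $g_a$ from that arc satisfy, at every point,
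\[
g_1\ne g_0\quad\text{and}\quad\Big|\frac{g_a-g_0}{g_1-g_0}-a\Big|<\eps.
\]

\begin{lem}\label{lem:pattern}
Every such set $S$ appears at every point of $K$.
\end{lem}

\begin{proof}
The set of points where $S$ appears is a compact union of leaves. It is forward invariant, by one step of Lemma~\ref{lem:shadow}(iii) with base point on $\gamma_0$. By minimality, it suffices to make $S$ appear somewhere.

We use the following rescaling. Given $z_n\in K$ and $\eps_n\to0$, let $m=m_n\geq1$ be the least integer with $\eps_nJ^u_m(z_n)\ge m$. Then $m\to\infty$ and $\eps_nJ^u_m(z_n)\le Cm$. Fix $R$, and let $I_n$ be the preimage under $F^m$ of the arc of radius $R$ about $F^mz_n$. Then $|I_n|=o(\eps_n)$, and on $I_n$ we have
\[
\eps_n\sum_{j\le m}J^c_j\le C_R\,\eps_n2^{-m}J^u_m(z_n)\to0.
\]
So Lemma~\ref{lem:shadow} applies for $m$ steps to any leaf at vertical distance $O(\eps_n)$ from $I_n$. It produces an arc whose distance in $M$ from $F^mI_n$ tends to zero.

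Let $\alpha,\beta\subset K$ be crossing arcs. For $S=\{0,1\}$, choose $z_n\in\beta$ at distance $\eps_n\to0$ along $\beta$ from the nearest intersection with $\alpha$. The displacement of $\alpha$ from $I_n$ is $O(\eps_n)$ and nowhere zero. Hence $\{0,1\}$ appears at any limit of the points $F^{m_n}z_n$.

Now suppose that $S$ appears everywhere, and let $b\in(0,1)$. Take a sequence of families $(\gamma_a)$ realising $S$ and converging to an arc slightly longer than $\alpha$. The arc $\beta$ passes from one side of the strip between $\gamma_0$ and $\gamma_1$ to the other. So it contains a point $z_n$ at relative height $b$ in this strip. Let $\eps_n$ be the width of the strip there. Since $|I_n|=o(\eps_n)$, the relative height is $b+o(1)$ on all of $I_n$. The angles between the arcs $\gamma_a$ tend to zero, so by Lemma~\ref{lem:shadow}(iii) all relative heights change by $o(1)$ under $F^m$. Thus $S\cup\{b\}$ appears at any limit of the points $F^{m_n}z_n$.
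\end{proof}

\begin{lem}\label{lem:many}
There is $L$ such that for every $k$ there is $\rho>0$ with the following property. Every arc $P\subset K$ with $L\le|P|\le5L$ is crossed by $k$ arcs of $K$ whose lifts are more than $2\rho$ apart. These arcs can be taken from a finite list.
\end{lem}

\begin{proof}
The leaves of $K$ which cross no leaf of $K$ form a compact, backward invariant, proper subset of $K$. By minimality it is empty. By compactness, there is $L$ such that every arc of length $L$ in $K$ is crossed in its interior by an arc $\beta\subset K$. Lemma~\ref{lem:pattern} gives $k$ arcs close to $\beta$ with disjoint lifts. They cross every arc near $P$, and compactness gives a finite list and a uniform $\rho$.
\end{proof}

Crossing also separates $K$ from the other minimal laminations.

\begin{lem}\label{lem:trap}
There is an open set $U\subset\bbT^2$ meeting $\pi K$ such that the closure of $\bigcup_{n\ge0}f^nU$ is disjoint from the projection of every other minimal lamination.
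\end{lem}

\begin{proof}
Take crossing arcs $\alpha,\beta\subset K$. By Lemma~\ref{lem:pattern}, there are lifted arcs of $K$, ordered along verticals as $\alpha_1<\alpha_2<\alpha_3$ near $\alpha$ and $\beta_1<\beta_2<\beta_3$ near $\beta$. Let $\tilde U$ be the set of points strictly between $\alpha_1$ and $\alpha_3$ and strictly between $\beta_1$ and $\beta_3$. It is bounded and open, it contains a point of $\alpha_2\cap\beta_2$, and its boundary projects into $\pi K$. Each $\tf^n\tilde U$ is then also a bounded set whose boundary projects into $\pi K$.

Let $K_2$ be another minimal lamination and let $0<\eps<d(\pi K,\pi K_2)$. The $\eps$-neighbourhood of a lifted leaf of $K_2$ is connected and unbounded, and it misses the boundary of $\tf^n\tilde U$. So it misses $\tf^n\tilde U$. Take $U$ to be the projection of $\tilde U$.
\end{proof}

We finish the section with the case of positive exponents.

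\begin{lem}\label{lem:interior}
If every $u$-Gibbs measure on $K$ has positive centre exponent, then $\pi K$ contains a disc.
\end{lem}

\begin{proof}
By (G3), for each $C'$ there is $N$ such that every unit arc of $K$ contains a point where $J^c_N\ge C'$. Take $C'$ large and choose nested subarcs, using bounded distortion. We find in every unit arc of $K$ a point $y$ such that $\|(Df^N)^{-1}\|\le1/4$ at $\pi F^{jN}y$ for all $j\ge0$.

Hence there is $r>0$ such that, for each multiple $m$ of $N$, the inverse branch $g$ of $f^m$ along this orbit is defined on the disc $B$ of radius $r$ about $\pi F^my$, and the intermediate preimages of $B$ shrink geometrically. As in the proof of Lemma~\ref{lem:shadow}, distances and angles are summable along the branch. So $J^c_j(z)\asymp J^c_j(y)$ whenever $j\le m$ and $\pi z\in gB$. It follows that
\[
\operatorname{diam}gB\le C/J^c_m(y),\qquad\sum_{j\le m}J^c_j(z)\le CJ^c_m(y).
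\]

Let $q$ be large and even, and realise $S=\{0,1/q,\dots,1\}$ by arcs forming a very thin strip. Choose $y$ as above on $\gamma_{1/2}$, and let $\delta$ be the width of the strip at $y$. Choose $m$ with $J^c_m(y)\asymp1/\delta$, large enough that $gB$ lies in the strip. The constants here do not depend on $q$. Every point of $gB$ is within vertical distance $C\delta/q$ of some $\gamma_a$. By Lemma~\ref{lem:shadow}, every point of $B$ is within $C/q$ of $\pi K$. Letting $q\to\infty$ gives a disc of radius $r$ in $\pi K$.
\end{proof}

\section{Neutral measures}\label{sec:neutral}

This section contains the main step.

\begin{prop}\label{prop:unique}
Let $K'$ be a lamination which contains only one minimal lamination $K$, and let $\mu$ be an ergodic $u$-Gibbs measure on $K$. Suppose that $\lambda^c(\mu)<0$, or that $\lambda^c(\mu)=0$ and $K$ is crossing. Then $\mu$ is the only $u$-Gibbs measure on $K'$.
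\end{prop}

We will show that every arc of $K'$ can be made to spend most of its expected time following typical orbits of $\mu$. The first lemma explains why this suffices. A \emph{stopping partition} of an arc $\Gamma$ is a finite partition into arcs $I$, with integers $\tau_I\ge1$ such that $|F^{\tau_I}I|>1$. We regard $\tau$ as a function on $\Gamma$ and write $S_\tau\varphi=\sum_{j<\tau}\varphi\circ F^j$.

\begin{lem}\label{lem:concat}
Let $\varphi\ge0$ be continuous and $c>0$. Suppose that every arc $\Gamma\subset K'$ with $1\le|\Gamma|\le2$ has a stopping partition with $\int_\Gamma S_\tau\varphi<c\int_\Gamma\tau$. Then $\nu(\varphi)\le Cc$ for every ergodic $u$-Gibbs measure $\nu$ on $K'$, where $C$ depends only on $f$.
\end{lem}

\begin{proof}
The hypothesis is an open condition on $\Gamma$, so by compactness the times $\tau$ can be taken uniformly bounded. Choose $\Gamma$ such that almost all of its points are generic for $\nu$. Apply its stopping partition, cut each $F^{\tau_I}I$ into arcs with lengths in $[1,2]$, apply their stopping partitions, and so on. After $n$ rounds the total time $\tau_n$ lies between $n$ and a constant multiple of $n$. By bounded distortion, applied once to each round, $\int_\Gamma S_{\tau_n}\varphi\le Cc\int_\Gamma\tau_n$. Since $S_{\tau_n}\varphi/\tau_n\to\nu(\varphi)$ almost everywhere and boundedly, the claim follows.
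\end{proof}

Fix a large $L$ as in Lemma~\ref{lem:many} and use the plaques of Lemma~\ref{lem:plaques}. If $\lambda^c(\mu)<0$, any large $L$ will do, and we take $k=0$ in what follows. Unless we say otherwise, constants in this section depend only on $f$ and $L$. Probabilities and expectations refer to $\mu$.

Let $P_t=P_t(x)$ be the plaque containing $F^tx$. It determines all earlier plaques, so the $\sigma$-algebras $\cG_t$ generated by the $P_t$ increase. For $s\le t$, put
\[
Q_{s,t}=F^{-(t-s)}P_t\subset P_s.
\]
By (G2), given $P_s$, each possible value of $Q_{s,t}$ has probability comparable to its length. There are at most $C^{t-s}$ such values, and $|Q_{s,t+1}|\asymp|Q_{s,t}|$.

It is convenient to replace $J^c_t$ by a cocycle that depends only on plaques, as in Sinai's lemma. Let $o(x)$ be the midpoint of $P_0(x)$ and set
\[
h(x)=\prod_{j\ge1}\frac{J^c(F^{-j}x)}{J^c(F^{-j}o(x))},\qquad W_t(x)=J^c_t(x)\frac{h(x)}{h(F^tx)}\quad(t\in\bbZ).
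\]
Then $h\asymp1$, and for $t\geq s$ the ratio $W_t/W_s=W_{t-s}\circ F^s$ is $\cG_t$-measurable. Domination gives
\begin{equation}\label{eq:dom}
\frac{W_t}{W_s}\le\frac{C\,2^{-(t-s)}}{|Q_{s,t}|},\qquad|Q_{s,t}|\sum_{j=s}^t\frac{W_j}{W_s}\le C\,2^{-(t-s)}.
\end{equation}
Define $u_t$ by $u_0=0$ and $u_{t+1}=u_t+W_t$.

We will choose a large integer $k$, take $\rho$ from Lemma~\ref{lem:many}, and then choose a small $\eta>0$. None of these depends on the arc $\Gamma\subset K'$ that we now fix. Consider the points of $M$ about which arcs of every length are limits of subarcs of $F^n\Gamma$ as $n\to\infty$. They form a lamination in $K'$, which therefore contains $K$. Hence there is $n_1$ such that the \emph{web} $F\Gamma\cup\dots\cup F^{n_1}\Gamma$, with a segment of length $2$ removed from each end of each arc, has the following properties for every plaque $P\subset K$.
\begin{enumerate}[label=(\alph*)]
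\item $P$ slides onto an arc of the web along verticals of length at most $\eta$.
\item $P$ contains $k$ \emph{marked points}, more than $\rho$ apart, each of which has the same projection as a point of the web.
\end{enumerate}
We make these choices in a Borel way. Near a marked point, $P$ slides onto the web along verticals whose length is at most $C$ times the distance to the marked point.

At each time $s$ the orbit thus has $k+1$ ways to follow the web. We record them as \emph{tickets} $(s,i)$ with $0\le i\le k$, using constants $\kappa_1$ and $n_0$ to be fixed in a moment.
\begin{itemize}
\item The ticket $(s,0)$ is \emph{issued} and \emph{released} at time $s$. Its \emph{size} is $e=\eta$.
\item For $i\ge1$, let $r$ be the first time $t$ at which $Q_{s,t}$ does not contain the $i$th marked point of $P_s$. If $r>s+n_0$, the ticket $(s,i)$ is \emph{issued} at time $s+n_0$, is \emph{pending} until it is \emph{released} at time $r$, and has \emph{size} $e=|Q_{s,\min(t,r)}|$ at time $t$. Otherwise it is never issued.
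\end{itemize}
The \emph{deadline} of an issued ticket is $D=u_s+\kappa_1W_s/e$. It is non-decreasing in time, and constant after release. The ticket is \emph{valid} at time $t$ if $u_{t+1}\le D$, that is, if
\[
e\sum_{j=s}^tW_j/W_s\le\kappa_1.
\]
All of these notions at time $t$ are $\cG_t$-measurable.

The vertical distance from $F^sx$ to the corresponding piece of the web is at most $Ce$. We fix $\kappa_1$ so small that validity at time $t$ implies \eqref{eq:budget} for this pair of points, with $n=t+1-s$. By \eqref{eq:dom}, we can then fix $n_0$ so that pending tickets are always valid. We also take $n_0$ so large that the sliding near a marked point is defined on any $Q_{s,s+n_0}$ containing it. The expected number of tickets pending at a given time is at most $Ck$.

\begin{lem}\label{lem:cover}
If $k$ is large and then $\eta$ is small, almost surely infinitely many tickets are valid at time $0$.
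\end{lem}

\begin{proof}
If $\lambda^c(\mu)<0$, the event $\sum_{j\ge0}W_j\le\kappa_1/\eta$ has positive probability for small $\eta$. By ergodicity, infinitely many tickets $(s,0)$ with $s<0$ are valid. So suppose that $\lambda^c(\mu)=0$.

For $t\ge0$, let $D_t$ be the largest deadline at time $t$ among issued tickets with $s\ge0$. Put
\[
R_t=D_t-u_t,\qquad b_t=\frac{W_t}{R_t},\qquad Y_t=\frac1{R_t}\exp\sum_{0\le j<t}b_j.
\]
The ticket $(t,0)$ shows that $0<b_t\le\eta/\kappa_1$. We will prove that $Y_t$ is almost surely bounded.

Divide time into cycles, starting from $0$. Let $\eps=\kappa_1/7$. A cycle which starts at $s$ ends at the first time $s'>s$ such that either $Q_{s,s'}$ contains no marked point of $P_s$, or $|Q_{s,s'}|\le\eps b_s$. Let $G$ be the event that $|Q_{s,s'}|\le\eps b_s$, and let
\[
V=\frac{u_{s'}-u_s}{R_s}=b_s\sum_{s\le t<s'}\frac{W_t}{W_s}.
\]
We need three estimates.

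First, $|Q_{s,t}|>\eps b_s$ for $s\le t<s'$. So by \eqref{eq:dom}, the term of $V$ with $t=s+j$ is at most $\min(C^j\eta/\kappa_1,\,C2^{-j}/\eps)$. Thus $V\le1/2$ if $\eta$ is small.

Second, at most $\min(2k,C^j)$ values of $Q_{s,s+j}$ contain a marked point. By \eqref{eq:dom} again,
\begin{equation}\label{eq:loss}
\E[V\mid\cG_s]\le Cb_s\sum_{j\ge0}2^{-j}\min(2k,C^j)=b_s\cdot o(k)\qquad(k\to\infty).
\end{equation}

Third, follow nested arcs $Q_{s,t}$ containing a given marked point until the length is first at most $\eps b_s$. The resulting arc has length at least $\eps b_s/C$ and lies in $G$. If $\eta/7\le\rho$, distinct marked points give arcs with disjoint interiors. Therefore
\begin{equation}\label{eq:gain}
\mu(G\mid\cG_s)\ge k\eps b_s/C.
\end{equation}

Since $D_t$ is non-decreasing, $R_t\ge(1-V)R_s$ throughout the cycle. Hence $\sum_{s\le t<s'}b_t\le2V$, and
\[
Y_t/Y_s\le\frac{e^{2V}}{1-V}\le1+10V\qquad(s\le t\le s').
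\]
On $G$, the arc $Q_{s,s'-1}$ contains a marked point, and $s'-s>n_0$ if $\eta$ is small. The corresponding ticket has deadline at least $u_s+\kappa_1W_s/(\eps b_s)=u_s+7R_s$ at time $s'$. So $R_{s'}\ge6R_s$ and $Y_{s'}/Y_s\le\exp(1)/6<1/2$. By \eqref{eq:loss} and \eqref{eq:gain}, if $k$ is large then
\[
\E[Y_{s'}\mid\cG_s]\le Y_s\Big(1+10\,\E[V\mid\cG_s]-\tfrac12\mu(G\mid\cG_s)\Big)\le Y_s.
\]
Thus $Y$ is a positive supermartingale along the ends of the cycles. It follows that $Y^*=\sup_tY_t$ is almost surely finite.

Write $\Sigma_t=\sum_{0\le j<t}b_j$. Then
\[
e^{\Sigma_{t+1}}-e^{\Sigma_t}\le2b_te^{\Sigma_t}=2W_tY_t,
\]
so $e^{\Sigma_t}\le1+2Y^*u_t$. Since $\lambda^c(\mu)=0$, the ergodic theorem gives $u_t=e^{o(t)}$. Hence $\Sigma_t/t\to0$ almost surely, and so also in expectation.

By stationarity, $1/b_t$ has the same law as the largest deadline at time $0$ among issued tickets with $s\ge-t$. This maximum increases with $t$, so it must tend to infinity almost surely. Each deadline is finite, so infinitely many of them exceed $u_1=1$.
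\end{proof}

The tickets that last longest might do so along orbits which are not typical for $\mu$. To prevent these orbits from dominating, we keep only a fixed number of released tickets at each time.

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Let $\varphi\ge0$ be a Lipschitz function on $\bbT^2$, let $c>2\mu(\varphi)$, and let $\Gamma\subset K'$ have length in $[1,2]$. We will find a stopping partition of $\Gamma$ with
\begin{equation}\label{eq:goal}
\int_\Gamma S_\tau\varphi<Cc\int_\Gamma\tau,
\end{equation}
where $C$ does not depend on $\varphi$, $c$ or $\Gamma$. By Lemma~\ref{lem:concat}, every ergodic $u$-Gibbs measure $\nu$ on $K'$ then satisfies $\nu\le C\mu$ on $\bbT^2$, and so $\nu=\mu$.

\smallskip
\emph{Choosing a ticket.} Fix large integers $m$ and $T$, and consider the tickets with $s\ge0$ which are issued before time $T$. Let $N_t$ be the number of them which are released and valid at time $t$. Among these, \emph{select} the $\min(m,N_t)$ tickets with the largest deadlines, breaking ties by a fixed ordering of the pairs $(s,i)$. A released ticket which is not selected is never selected later, because the tickets ranked above it remain valid as long as it does.

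For each issued ticket, let $\sigma$ be the first time at which it is released and not selected, or $T$ if this is earlier. This is a stopping time. From its issue until just before $\sigma$, the ticket is pending or selected, and hence valid.

By Lemma~\ref{lem:cover} and stationarity, $N_t\to\infty$ in probability. Summing over the tickets, with those that are not issued contributing zero, we get for large $T$
\begin{align*}
\sum\E[\sigma-s]&\ge\sum_{t<T}\E\min(m,N_t)\ge mT/2,\\
\sum\E\big[S_{\sigma-s}\varphi\circ F^s\big]&\le T\big(m\,\mu(\varphi)+Ck\|\varphi\|_\infty\big).
\end{align*}
There are at most $(k+1)T$ tickets, and $c/2>\mu(\varphi)$. So, given any $B$, we can take $m$ and then $T$ large and find a ticket $(s,i)$ and a value $P$ of $P_s$ such that
\begin{equation}\label{eq:ticket}
\int_{I_0}(c\tau-S_\tau\varphi)\,d\mu_P>B.
\end{equation}
Here $\tau=\sigma-s$, $\mu_P$ is the conditional measure on $P$, and $I_0\subset P$ is the arc on which the ticket is issued.

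\smallskip
\emph{Moving it to the web.} The arc $I_0$ is divided into finitely many arcs $I$ on which $\tau$ is constant and $F^\tau I$ is a plaque. Slide $I_0$ onto the corresponding arc $F^n\Gamma$ of the web. Lemma~\ref{lem:shadow} applies at each $x\in I$ for $\tau$ steps. For $j\le\tau$, write $z_j(x)=F^{-j}y_j\in F^n\Gamma$. Then $F^\tau z_\tau(I)$ is obtained by sliding a plaque along short verticals. As $L$ is large, its length is greater than $3$.

The arcs $z_\tau(I)$ need not fit together exactly, so we adjust their ends. Send each endpoint $x$ of an arc $I$ to $z_{\tau'}(x)$, where $\tau'$ is the larger of the times of the arcs adjacent to $x$. By Lemma~\ref{lem:shadow}, this moves each end of $F^\tau z_\tau(I)$ by at most $C\kappa$, with $C$ depending only on $f$. We may assume that this is less than $1$. We obtain consecutive arcs $I'$ with $1<|F^\tau I'|\le C$, which form an arc $I_0'\subset F^n\Gamma$ of bounded length.

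By Lemma~\ref{lem:shadow}(ii) and bounded distortion, $|I'|\asymp|I|$, and the values of $S_\tau\varphi$ on $I$ and $I'$ differ by at most $C\operatorname{Lip}(\varphi)$. Put $X=\int_{I_0}\tau\,d\mu_P$. By \eqref{eq:ticket},
\[
X>B/c,\qquad\int_{I_0'}\tau\ge X/C,\qquad\int_{I_0'}S_\tau\varphi\le CcX+C\operatorname{Lip}(\varphi).
\]

\smallskip
\emph{Returning to $\Gamma$.} Give each arc $F^{-n}I'\subset\Gamma$ the time $n+\tau$. At most two arcs of $\Gamma$ remain. Stop each of them at the first positive time when its length exceeds $1$, which contributes at most $C$ to $\int\tau$. On $I_0'$ the derivative of $F^{-n}$ is comparable to a constant $w\ge C^{-n_1}$. The resulting stopping partition satisfies
\[
\int_\Gamma\tau\ge wX/C,\qquad\int_\Gamma S_\tau\varphi\le CcwX+C',
\]
where $C'$ depends on $\varphi$ and $n_1$ but not on $B$. Taking $B$ large gives \eqref{eq:goal}.
\end{proof}

Combining this with the previous section gives a complete description near a crossing lamination.

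\begin{prop}\label{prop:cross}
Let $K$ be a crossing minimal lamination.
\begin{enumerate}[label=(\roman*)]
\item If $K$ is the only minimal lamination in a lamination $K'$, then either $K'$ carries a unique $u$-Gibbs measure, or every $u$-Gibbs measure on $K'$ is supported on $K$ and has positive centre exponent.
\item There is an ergodic measure $\mu_K$ with support $\pi K$ whose basin contains almost every point of the set $U$ in Lemma~\ref{lem:trap}.
\end{enumerate}
\end{prop}

\begin{proof}
If some ergodic $u$-Gibbs measure on $K$ has $\lambda^c\le0$, then Proposition~\ref{prop:unique} gives (i). Otherwise $\pi K$ contains a disc, by Lemma~\ref{lem:interior}. The support of an ergodic $u$-Gibbs measure $\nu$ on $K'$ contains $K$, so $\nu$ gives positive measure to the forward invariant set $\pi^{-1}(\pi K)$. Points of this set converge to $K$, and hence $\nu(K)=1$.

For (ii), let $K'$ be the largest lamination which projects into the closure of $\bigcup f^nU$. It contains $K$ and no other minimal lamination. By (G3), for almost every $p\in U$ all limits of the empirical measures of $p$ are $u$-Gibbs measures on $K'$. In the first case of (i) we are done. In the second, these measures have exponents bounded below by some $c>0$, so $p\in H_c$. By Lemma~\ref{lem:abv}, almost every such $p$ lies in the basin of an ergodic absolutely continuous measure. Its support is $\pi K$ by minimality, and the same lemma shows that there is only one such measure.
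\end{proof}

\section{Laminations without crossings}\label{sec:nocross}

When leaves do not cross, the topology of the torus takes over. We begin with a general observation.

\begin{lem}\label{lem:two}
If there are two distinct minimal laminations, then there is a rational line $\Lambda\subset\bbR^2$ with the following property. For every minimal lamination $K$, all loops sufficiently close to $\pi K$ have homology class in $\Lambda$, and some of these classes are non-zero.
\end{lem}

\begin{proof}
Lifted leaves are unbounded, so closing up long arcs gives essential loops arbitrarily close to $\pi K$. Loops close to distinct minimal laminations are disjoint, and so their classes are parallel.
\end{proof}

The rest of the section proves the following.

\begin{prop}\label{prop:nocross}
Let $K$ be a minimal lamination which is not crossing, and suppose that none of its leaves projects to a closed curve. Then $f$ has a physical measure whose basin has full area. It is ergodic, and either it is the only $u$-Gibbs measure or all $u$-Gibbs measures have positive centre exponent.
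\end{prop}

Let $\cL$ be the set of all lifts of leaves of $K$. It is closed under limits, integer translations and $\tf$. Its curves do not cross, but we must allow them to touch.

\begin{lem}\label{lem:strip}
No curve of $\cL$ stays within bounded distance of a line of rational slope.
\end{lem}

\begin{proof}
Suppose that $\gamma$ does, and orient it. Since $\gamma$ is unbounded, there is an integer vector $v\ne0$ parallel to the line such that $\gamma$ and $\gamma+v$ pass close to each other with nearly the same oriented tangent. Their left sides then intersect, and so do their right sides. As the curves do not cross, their left sides are nested. So the sequence $\gamma_m=\gamma+mv$ is monotone.

After possibly changing the sign of $v$, the curves $\gamma_m$ with $m\ge0$ all meet one compact set. Let $\gamma_\infty\in\cL$ be a limit of a subsequence. By monotonicity, the whole sequence converges along each compact arc of $\gamma_\infty$. The same then holds for each translate $\gamma_\infty+jv$. Since $\gamma_\infty$ is unbounded and stays near the line, it meets a common vertical with $\gamma_\infty+jv$ for some $j\ne0$. Each $\gamma_m$ meets this vertical at most once, so the two limits coincide. Thus $\gamma_\infty$ projects to a closed curve, a contradiction.
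\end{proof}

\begin{lem}\label{lem:theta}
There are a linear functional $\ell$ on $\bbR^2$ which is injective on $\bbZ^2$, a real number $\lambda\neq0$ with $|\lambda|\ne1$, and a continuous function $\theta:\bbR^2\to\bbR$ such that
\[
\theta(p+v)=\theta(p)+\ell(v)\quad(v\in\bbZ^2),\qquad\theta\circ\tf=\lambda\theta+\mathrm{const}.
\]
The function $\theta$ is monotone along verticals and constant along the lift of every leaf of $M$. Each of its values is taken on a curve of $\cL$.
\end{lem}

\begin{proof}
Choose coordinates in which the closed vertical has class $(0,1)$. Its lifts cut $\bbR^2$ into rational strips. By Lemma~\ref{lem:strip} and compactness, every sufficiently long arc of a curve of $\cL$ meets one of these lifts. Each lift is met at most once, so the curves of $\cL$ cross them all in order. Each curve therefore separates top from bottom, and has bounded oscillation over bounded horizontal ranges. In particular $\cL$ is totally ordered.

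Fix $\gamma_0\in\cL$. The vectors $v$ with $\gamma_0+v\ge\gamma_0$ form the positive cone of a total order on $\bbZ^2$. So there is a linear functional $\ell\ne0$ such that $\ell(v)>0$ implies $\gamma_0+v\ge\gamma_0$. The cone contains $(\pm1,N)$ for large $N$, so $\ell(0,1)>0$. If $\ell(p'-p)$ were very large for some $p,p'\in\gamma_0$, there would be $v$ with $\ell(v)>0$ and $p+v$ strictly below $\gamma_0$. Hence $\ell$ is bounded on $\gamma_0$, and by Lemma~\ref{lem:strip} it is injective on $\bbZ^2$.

Every curve of $\cL$ lies between two translates of $\gamma_0$. This applies to $\tf\gamma_0$, and $\tf-A$ is bounded, so $\ell\circ A=\lambda\ell$ for some $\lambda\ne0$. If $\lambda=\pm1$, then $A=\pm I$ by injectivity of $\ell$. The image of a unit arc under $\tf^n$ would then have diameter $O(n)$ and length $O(n^2)$, which is impossible. So $|\lambda|\ne1$.

For $\gamma\in\cL$, let $t(\gamma)=\sup\{\ell(v):\gamma_0+v\le\gamma\}$. This function is monotone, and since $\ell(\bbZ^2)$ is dense,
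\[
t(\gamma+v)=t(\gamma)+\ell(v),\qquad t(\tf\gamma)=\lambda t(\gamma)+t(\tf\gamma_0).
\]
Let $\theta^-(p)$ be the supremum of $t$ over the curves strictly below $p$, and $\theta^+(p)$ the infimum over those strictly above $p$. Then $\theta^+-\theta^-$ is non-negative and bounded. The values of $t$ on $\tf\cL$ are dense, so $\theta^\pm$ can be computed from $\tf\cL$ alone. This gives
\[
(\theta^+-\theta^-)\circ\tf=|\lambda|(\theta^+-\theta^-),
\]
and hence $\theta^+=\theta^-$. Call this function $\theta$. It is both upper and lower semicontinuous, it equals $t(\gamma)$ on $\gamma$, and it satisfies the two identities in the statement. It is monotone along verticals because they meet each curve at most once. Since $\cL$ is closed, every value is taken on one of its curves.

Two distinct curves with the same value enclose an open set on which $\theta$ is constant. So all but countably many values are taken on only one curve $\gamma\in\cL$. Any lift of $f^n$ maps $\cL$ into $\cL$ and acts bijectively on the values, so the preimage of such a $\gamma$ is again in $\cL$. All preimages of $\gamma$ are thus tangent to the cones, which means that $\gamma$ is the unstable curve of its points for every choice of past. A lifted leaf on which $\theta$ is not constant would meet such a $\gamma$, and therefore coincide with it. This is absurd.
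\end{proof}

Closing up long arcs of $K$ gives loops near $\pi K$ with classes $v$ such that $|v|\to\infty$ and $\ell(v)$ is bounded. These classes cannot lie in one rational line. By Lemma~\ref{lem:two}, $K$ is the only minimal lamination.

\begin{lem}\label{lem:sign}
Let $\nu$ be an ergodic $u$-Gibbs measure. Then $\lambda^c(\nu)$ is non-zero and has the sign of $\log|\lambda|$. Moreover, $\theta$ is not constant on any lifted disc of positive $\nu$-measure.
\end{lem}

\begin{proof}
Regard $\nu$ as a measure on the unit square. By continued fractions, there are $c>0$ and arbitrarily large $q$ such that $|\ell(v)|\ge c/q$ for all integer vectors with $0<|v|\le q$. Put $r=c/4q$. We claim that there is $a>0$ such that, for all these $r$ and every interval $I$ of length $3r$,
\begin{equation}\label{eq:frost}
\nu(\theta^{-1}I)\le Cr^a.
\end{equation}
Disintegrate $\nu$ over plaques with $L=q/10$. Since $\theta$ is constant on a lifted plaque, the plaque can meet $\theta^{-1}I$, reduced modulo $\bbZ^2$, in only one translate of the square. So this part of it has length at most $C$. The plaque needs $n\ge(\log q)/C$ backward iterates to reach length about $1$, and by then this part has length at most $C10^{-n}$. Now (G2) gives \eqref{eq:frost}, and with it the last statement of the lemma.

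Let $X_r$ be the set of points of the square which lie on a vertical segment of length $r^{a/4}$ along which $\theta$ varies by at most $r$. Leaves are uniformly transverse to verticals and $\theta$ is constant on them. So for $p\in X_r$, the function $\theta$ is within $r$ of $\theta(p)$ on a nearby disc of radius $r^{a/4}/C$. Comparing areas, $\theta(X_r)$ is covered by $Cr^{-a/2}$ intervals of length $3r$. Thus $\nu(X_r)\le Cr^{a/2}\to0$ along our sequence of values of $r$.

Suppose that $|\lambda|>1$ and $\lambda^c(\nu)\le0$. For each $\eps>0$ we have $\sum_{j\le n}J^c_j(x)\le e^{\eps n}$ with probability tending to $1$. For such $x$, Lemma~\ref{lem:shadow} applies to every point $p$ within vertical distance $\kappa e^{-\eps n}$ of $\pi x$, with any choice of past. Since $\theta$ is constant on leaves, we get $|\lambda|^n|\theta(p)-\theta(\pi x)|\le C$. Choose $n$ such that $|\lambda|^{-n}$ is a small fixed fraction of $r$, up to a bounded factor. If $\eps$ is small, then $\pi x\in X_r$ with probability tending to $1$, a contradiction.

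Suppose that $|\lambda|<1$ and $\lambda^c(\nu)\ge0$. Apply Lemma~\ref{lem:shadow} with $\delta=\kappa/\sum_{j\le n}J^c_j(x)$. With probability tending to $1$ we have $|\delta_n|\ge e^{-\eps n}$. The values of $\theta$ at the two ends of this vertical segment differ by at most $C|\lambda|^n$, and $\theta$ is monotone along it. Choosing $n$ in the same way gives $\pi F^nx\in X_r$ with probability tending to $1$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nocross}]
If $|\lambda|<1$, then Proposition~\ref{prop:unique} with $K'=M$ shows that there is only one $u$-Gibbs measure. By (G3), its basin has full area.

If $|\lambda|>1$, then all $u$-Gibbs measures have positive exponent. By (G3) and Lemma~\ref{lem:abv}, almost every point lies in the basin of an ergodic absolutely continuous $u$-Gibbs measure. Let $\nu$ be one of them, and take the disc given by Lemma~\ref{lem:abv}. The function $\theta$ is not constant on a lift of this disc, so the disc meets $\pi K$. The support of every $u$-Gibbs measure contains $\pi K$, and hence $\nu$ is the only such measure.
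\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

We now distinguish $f$ from the iterate fixed in Section~\ref{sec:prelim}. Laminations refer to that iterate.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If some minimal lamination is not crossing, apply Proposition~\ref{prop:nocross}. So suppose that they all are, and let $U_K$ be the open set given by Lemma~\ref{lem:trap} for each of them.

There are only finitely many minimal laminations. Otherwise, distinct ones $K_n$ would converge in the Hausdorff topology to a lamination. This limit contains a minimal lamination $K$, and then $\pi K_n$ meets $U_K$ for all large $n$. This contradicts Lemma~\ref{lem:trap}.

By (G3), the orbit of almost every point accumulates on the support of a $u$-Gibbs measure. It therefore enters some $U_K$. Preimages of sets of zero area have zero area, so by Proposition~\ref{prop:cross} almost every point lies in the basin of some $\mu_K$. The map $f$ permutes these measures, whose supports are disjoint. Averaging over the cycles of this permutation gives the physical measures of $f$.
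\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The map $f$ permutes the minimal laminations. If there were two of them, $A$ would preserve the rational line of Lemma~\ref{lem:two} and so would have an integer eigenvalue. Thus there is just one, $K$, and $f$ preserves it.

If $K$ is crossing, then by the previous proof there is a single physical measure, whose basin has full area. Suppose that $K$ is not crossing. If a leaf of $K$ projected to a closed curve of class $v\ne0$, its image would be a closed curve of class $Av$ which does not cross it. Then $v$ would be an eigenvector of $A$. So there is no such leaf, and Proposition~\ref{prop:nocross} gives the same conclusion. Write $\mu_f$ for the physical measure.

By Propositions~\ref{prop:cross}(i) and~\ref{prop:nocross}, either $\mu_f$ is the only $u$-Gibbs measure, or all $u$-Gibbs measures have positive centre exponent. We use this to prove continuity. Let $f_n\to f$ and $\mu_{f_n}\to\mu$. By (G4), $\mu$ is $u$-Gibbs, which settles the first case.

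In the second case, (G4) shows that the $u$-Gibbs measures of $f_n$ also have positive exponent for large $n$. By Lemma~\ref{lem:abv}, $\mu_{f_n}$ is absolutely continuous. Its folding entropy $H_{\mu_{f_n}}(\mathcal B\mid f_n^{-1}\mathcal B)$, where $\mathcal B$ is the Borel $\sigma$-algebra, is then $\int\log|\det Df_n|\,d\mu_{f_n}$. For local diffeomorphisms, folding entropy is an infimum of conditional entropies of finite partitions. It is therefore upper semicontinuous in the map and the measure, and it is at most the entropy. Hence
\[
h_\mu(f)\ge\int\log|\det Df|\,d\mu.
\]
Both exponents of every ergodic component of $\mu$ are positive, so Ruelle's inequality shows that $\mu$ satisfies Pesin's entropy formula. By \cite{QZ02}, such a measure is absolutely continuous along unstable manifolds, which here are open sets. So $\mu$ is absolutely continuous. Since the basin of $\mu_f$ has full area, $\mu=\mu_f$.
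\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
One direction is Theorem~\ref{thm:A}. For the other, suppose that $A$ has integer eigenvalues. If one of them is $\pm1$, then $A$ itself is partially hyperbolic. Each of its basins lies in a finite union of circles, so it has no physical measure. If both have modulus greater than $1$, take the partially hyperbolic map homotopic to $A$ constructed in \cite[Section 3]{HH20}. It has two distinct attracting periodic orbits of circles, on which it is expanding. Each of them carries a physical measure.
\end{proof}

\end{document}
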